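\documentclass{amsart}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{a4wide}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\arsinh}{arsinh}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{CAT($-1$) structures for small cancellation quotients of CAT($-1$) groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be a group acting geometrically on a CAT($-1$) space. We add to $\Gamma$ relations of length at least $L$, with pieces no longer than a small multiple of $L^{2/5}$, and we prove that the quotient still acts geometrically on a CAT($-1$) space. As a consequence, generic quotients of torsion-free CAT($-1$) groups are CAT($-1$). The construction uses no walls and applies to groups with property (T).
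\end{abstract}
\maketitle

\section{Introduction}

Small cancellation over a negatively curved group goes back to M.~Gromov's essay \cite{Gro87}. It was developed by A.~Olshanskii \cite{Ols} and T.~Delzant \cite{Del}, and put in a geometric form by T.~Delzant and M.~Gromov \cite{DG}. Its basic principle is that a hyperbolic group stays hyperbolic when one adds long relations which have only short parts in common. Random relations are the typical example, see \cite{Oll}.

Hyperbolicity is a coarse property. The question we study here is whether the same principle holds for genuine negative curvature. A group is called \emph{CAT($-1$)} if it acts \emph{geometrically}, that is properly, cocompactly and by isometries, on a proper CAT($-1$) space. Since some hyperbolic groups are not even CAT(0) \cite{OAI}, an answer has to come from an actual construction.

Such constructions are known in special situations. Over a free group, M.~Gromov \cite{Gro01} and S.~Brown \cite{Bro} fold the presentation complex of a uniform $C'(1/6)$ presentation into a negatively curved complex. This relies on the fact that the space one starts with is a tree. Over a cubulated hyperbolic group, D.~Futer and D.~Wise \cite{FW} prove that random quotients at low density are cubulated, hence CAT(0). This relies on walls, which are not available for groups with property (T). For a general CAT($-1$) group, and even for a cocompact lattice in $\mathrm{Sp}(n,1)$, we know of no earlier result covering a single random relation.

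Our main theorem applies to every CAT($-1$) group. To measure pieces, we define the \emph{overlap} of a geodesic line $\ell$ with a geodesic line $\ell'$ as the diameter of $\{x\in\ell\mid d(x,\ell')\leq 10\}$. Replacing $10$ by another positive number changes it by a bounded amount.

\begin{theorem}\label{main}
Let $\Gamma$ be a group acting geometrically on a proper CAT($-1$) space $X$. There is a constant $C$, depending only on this action, with the following property. Let $D\geq1$ and let $R\subset\Gamma$ be a conjugation invariant set of hyperbolic isometries such that
\begin{enumerate}[label=(\roman*)]
\item if two elements of $R$ generate different subgroups, their axes have overlap at most $D$;
\item every element of $R$ has translation length at least $CD^{5/2}$.
\end{enumerate}
Then $\Gamma/\langle R\rangle$ is a CAT($-1$) group.
\end{theorem}

The hypothesis involves nothing but the length of the pieces and the length of the relators. In particular the constant $C$ does not depend on the axes or on their number, and the relators need not be proper powers.

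The difficulty is the following. The boundary of a negatively curved disc bends towards the disc. Hence a disc cannot be attached along a closed geodesic of $X/\Gamma$ unless the metric is modified nearby. Coning off convex subsets which lie far apart is a classical operation \cite{Gro01,FM}, but the axes of the relators are not far apart. Many of them pass through each unit ball, and they may cross or share segments.

We therefore begin by changing the space. We add one coordinate for each point $p$ of a net in $X$ and perturb the metric, so that along a geodesic line this coordinate records whether the line passes near $p$. The record remains visible at distance of order $D$ from $p$. Two lines with overlap at most $D$ then become disjoint, at distance at least a constant times $D^{-3/2}$ (Proposition~\ref{separation}). This leaves enough room to attach the discs. In both steps the curvature is controlled by a theorem of A.~Lytchak and S.~Stadler on conformal changes of singular spaces \cite{LS19,LS20}.

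Two limitations should be pointed out. First, our hypothesis is stronger than the linear condition $C'(\lambda)$ which suffices for hyperbolicity. We do not know whether $D^{5/2}$ can be replaced by $D$, and we do not reach random quotients at positive density. Second, the space we construct is proper but may have infinite dimension, even if $X$ is a manifold.

The hypothesis is nevertheless generic, as we check in Appendix~\ref{random}. This answers the question for any fixed number of random relations, and for many more.

\begin{theorem}\label{generic}
Let $\Gamma$ be a torsion-free non-cyclic group acting geometrically on a proper CAT($-1$) space $X$, and let $o\in X$. Choose $N\leq\exp(L^{1/3})$ elements $g_1,\dots,g_N$ independently and uniformly in $\{g\in\Gamma\mid d(o,go)\leq L\}$. With probability tending to $1$ as $L\to\infty$, the quotient $\Gamma/\langle\!\langle g_1,\dots,g_N\rangle\!\rangle$ is an infinite CAT($-1$) group.
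\end{theorem}

For example, let $\Gamma$ be a torsion-free cocompact lattice in $\mathrm{Sp}(n,1)$ with $n\geq2$. Its infinite proper quotients have property (T), and superrigidity prevents them from being linear \cite[\S 8]{Kap}. By Theorem~\ref{generic}, the generic ones are CAT($-1$).

\section{CAT($-1$) geometry}

\subsection{Convex functions}
Our reference for CAT($\kappa$) spaces is \cite{BH}. They are complete, but they are not assumed to be proper unless we say so. If $u$ is a locally Lipschitz function and $a$ is a continuous function on such a space, we write $u''\geq a$ when this inequality holds, in the sense of distributions, along every unit speed geodesic. The notation $|u'|\leq a$ has the analogous meaning.

Let $Y$ be a closed convex subset of a CAT($-1$) space. The distance function $d_Y$ is convex, and moreover
\begin{equation}\label{sinh}
(\sinh d_Y)''\geq\sinh d_Y .
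\end{equation}
This is elementary in the hyperbolic plane. In general, let $y,y'$ be the projections to $Y$ of two points $x,x'$, and apply Reshetnyak's majorization theorem \cite{Res} to the quadrilateral $xx'y'y$. In the majorizing hyperbolic quadrilateral, the distance to the side corresponding to $[y,y']$ is at least $d_Y$ along $[x,x']$, with equality at both ends. This gives \eqref{sinh}.

We call \emph{maximum principle} the following obvious fact. If a continuous function on a segment is at most $M$ at both ends, and is convex on each interval where it exceeds $M$, then it is at most $M$ everywhere.

\subsection{Conformal changes}
Let $Z$ be a geodesic space and let $F\colon Z\to\R$ be bounded and continuous. We denote by $e^FZ$ the length space in which a rectifiable curve $c$ of $Z$ has length $\int_c e^F$. The identity $Z\to e^FZ$ is bi-Lipschitz. We need the following special case, with non-optimal constants, of the theorem of Lytchak and Stadler on $\lambda$-convex conformal factors.

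\begin{theorem}[{\cite{LS20}}]\label{LS}
Let $Z$ be a CAT($-1$) space and let $F\colon Z\to(-\infty,0]$ be a bounded Lipschitz function with $F''\geq-1/8$. Then $e^FZ$ is a CAT($-1/2$) space.
\end{theorem}

We also have to locate the geodesics of $e^FZ$. We say that such a geodesic is \emph{naturally parametrized} if its speed, measured in $Z$, is equal to $e^F$.

\begin{lemma}\label{transfer}
Let $Z$ be a CAT(0) space and let $F$ be a bounded $\eta$-Lipschitz function on $Z$. Let $u$ be a locally Lipschitz function such that $u''\geq a$ and $|u'|\leq b$, where $a$ and $b$ are continuous. Then along any naturally parametrized geodesic $c$ of $e^FZ$ we have
\[(u\circ c)''\geq e^{2F}(a-5\eta b).\]
\end{lemma}

\begin{proof}
We first parametrize $c$ by its arc length in $Z$. Let $\sigma\colon[-t,t]\to Z$ be the constant speed geodesic of $Z$ from $c(-t)$ to $c(t)$. Let $d$ be its length and let $h$ be the maximum of $d(c(\tau),\sigma(\tau))$ for $|\tau|\leq t$. Since $c$ is minimizing in $e^FZ$,
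\[\int_{-t}^te^{F\circ c}\leq\frac d{2t}\int_{-t}^te^{F\circ\sigma}\leq\frac d{2t}\,e^{\eta h}\int_{-t}^te^{F\circ c},\]
so that $d\geq 2te^{-\eta h}$. Write $\tau=(2\lambda-1)t$. The point $c(\tau)$ is at distance at most $2\lambda t$ from $c(-t)$ and at most $2(1-\lambda)t$ from $c(t)$. The CAT(0) inequality gives
\[d(c(\tau),\sigma(\tau))^2\leq\lambda(1-\lambda)(4t^2-d^2)\leq t^2(1-e^{-2\eta h})\leq2\eta ht^2 .\]
Hence $h\leq2\eta t^2$, and $d/2t\to1$ as $t\to0$. Comparing $u(c(0))$ with $u(\sigma(0))$, we get
\[\liminf_{t\to0}\frac{u(c(t))+u(c(-t))-2u(c(0))}{t^2}\geq(a-4\eta b)(c(0)).\]
The same holds at every interior time. By Schwarz's criterion for convexity, we have $\ddot u\geq a-4\eta b$ as distributions, where dots are derivatives along $c$ with respect to arc length. The second derivative with respect to the natural parameter is $e^{2F}(\ddot u+\dot F\dot u)$, and $|\dot F\dot u|\leq\eta b$.
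\end{proof}

\begin{corollary}\label{tubes}
Assume moreover that $Z$ is CAT($-1$) and that $\eta\leq1/10$. Let $Y$ be a closed convex subset of $Z$ and let $\rho\geq10\eta$. Then any geodesic of $e^FZ$ with endpoints in $\{d_Y\leq\rho\}$ is contained in this set.
\end{corollary}

\begin{proof}
Apply Lemma~\ref{transfer} with $u=a=\sinh d_Y$ and $b=\cosh d_Y$. Where $d_Y>\rho$ we have $\tanh d_Y\geq5\eta$, so $u$ is convex along the geodesic. The maximum principle concludes.
\end{proof}

\section{Thickenings and separation of lines}

In this section $\Gamma$ acts geometrically on a proper CAT($-1$) space $(X,d)$. Our goal is the following statement.

\begin{proposition}\label{separation}
There is a constant $c_0\in(0,1]$, depending only on the action, such that for any $D\geq1$ one can find
\begin{itemize}
\item a proper CAT($-1$) space $(W,d_W)$ with a geometric action of $\Gamma$,
\item an equivariant $30D$-Lipschitz map $W\to X$,
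\item an equivariant map $\ell\mapsto\ell^\sharp$ from the geodesic lines of $X$ to those of $W$,
\end{itemize}
with the property that $d_W(\ell_1^\sharp,\ell_2^\sharp)\geq c_0D^{-3/2}$ whenever the overlap of $\ell_1$ with $\ell_2$ is at most $D$.
\end{proposition}

\subsection{The thickening}
Let $P\subset X$ be a finite union of orbits such that every point of $X$ is at distance at most $1$ from $P$. Let $m$ be the maximal number of points of $P$ in a closed ball of radius $5$. These data do not depend on $D$. We set
\[\kappa=\frac1{10D},\qquad\eta=\frac\kappa{100}.\]

For $s\in\ell^2(P)$ let $w(s)=\sqrt{1+|s|^2}$. We endow $\ell^2(P)$ with the Riemannian metric
\[g_B=|ds|^2-\frac{\langle s,ds\rangle^2}{w(s)^2}.\]
This is the hyperboloid model of a real hyperbolic space $B$, and $w$ is the hyperbolic cosine of the distance to the origin. Let $T$ be the warped product with base $B$, fiber $(X,\kappa d)$ and warping function $w$. Its points are the pairs $(x,s)\in X\times\ell^2(P)$, and its distance is given by
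\[\cosh d_T\big((x_1,s_1),(x_2,s_2)\big)=w(s_1)w(s_2)\cosh\big(\kappa d(x_1,x_2)\big)-\langle s_1,s_2\rangle .\]
A Lipschitz curve in $T$ has squared speed $g_B(\dot s,\dot s)+\kappa^2w^2|\dot x|^2$ almost everywhere. The base and the fiber are CAT($-1$), and we have $w''=w$ and $\inf w=1$. Thus $T$ is CAT($-1$), by the theorem of S.~Alexander and R.~Bishop on warped products \cite[Theorem 1.1]{AB}. The group $\Gamma$ acts on $T$, permuting the coordinates $s_p$. The projection $T\to(X,\kappa d)$ is $1$-Lipschitz, and it is an isometry on $X\times\{0\}$.

The preimage in $T$ of a segment of $X$ is a convex subset of a real hyperbolic space, on whose hyperboloid the $s_p$ are linear coordinates. Therefore, along a unit speed geodesic of $T$, we have
\begin{equation}\label{free}
s''=s,\qquad x(t)=\gamma(\beta(t)),
\end{equation}
where $\gamma$ is a unit speed geodesic of $X$ and $w^2\beta'$ is constant. Moreover $|s'|\leq w$ and $|w'|\leq w$. In particular $|\beta'|\leq1/\kappa$ and $|\beta''|\leq2/\kappa$. It follows from \eqref{free} that
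\[T_+=\{(x,s)\in T\mid |s|\leq\kappa\text{ and }s_p\geq0\text{ for all }p\in P\}\]
is a closed convex subset of $T$. On this subset the map $s$ is $2$-Lipschitz.

Fix a smooth non-increasing function $\chi\colon\R\to[0,1]$, equal to $1$ on $(-\infty,3]$ and to $0$ on $[4,\infty)$, and let $\chi_p(x)=\chi(d(x,p))$. Then $\sum_p\chi_p\geq1$, and at most $m$ of these functions are non-zero near any given point. We define a $\Gamma$-invariant function on $T_+$ by
\[F(x,s)=-\eps\sum_{p\in P}s_p\,\chi_p(x),\qquad\text{where }\eps=\eps_0\kappa .\]

\begin{lemma}\label{bounds}
If $\eps_0>0$ is small enough in terms of $m$ alone, then $-\eta\leq F\leq0$, the function $F$ is $\eta$-Lipschitz, and $F''\geq-1/8$.
\end{lemma}

\begin{proof}
Consider a unit speed geodesic of $T_+$. The function $d(\gamma(\cdot),p)$ is convex and $1$-Lipschitz. So $t\mapsto d(x(t),p)$ is $1/\kappa$-Lipschitz and its second derivative is at least $-2/\kappa$. As $-\chi$ is non-decreasing, there is a universal constant $C_1$ such that
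\[|\chi_p'|\leq C_1/\kappa,\qquad(-\chi_p)''\geq-C_1/\kappa^2 .\]
We also have $0\leq s_p\leq\kappa$, $|s_p'|\leq2$ and $s_p''=s_p$. The Leibniz rule gives
\[|F|\leq\eps m\kappa,\qquad|F'|\leq\eps m(2+C_1),\qquad F''\geq-\eps m\left(\kappa+\frac{5C_1}\kappa\right).\]
Since $\eps=\eps_0\kappa$ and $\eta=\kappa/100$, the lemma follows.
\end{proof}

We fix such an $\eps_0$, and we require in addition that $16m\eps_0^2\leq1$. By Theorem~\ref{LS}, the space $e^FT_+$ is CAT($-1/2$).

\subsection{Geodesics of the perturbed metric}
Although $X$ may be singular, the new coordinates obey an ordinary differential equation.

\begin{lemma}\label{ode}
Let $c=(x,s)$ be a naturally parametrized geodesic of $e^FT_+$, defined on an open interval, along which $|s|<\kappa$. Then for every $p\in P$ the function $s_p$ is of class $C^2$ and
\begin{equation}\label{motion}
s_p''=e^{2F}\big((1+F)s_p-\eps\chi_p\big).
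\end{equation}
\end{lemma}

\begin{proof}
Parametrize $c$ by its arc length in $T$ and use dots for the derivatives. Let $e_p$ be the basis vector of $\ell^2(P)$ at $p$. On $B$, the function $s_p$ has gradient $V(s)=e_p+s_ps$ and Hessian $s_pg_B$. Since $F$ is linear in $s$, the derivatives of $w^2$ and $F$ along $V$ are
\[V(w^2)=2s_pw^2,\qquad V(F)=s_pF-\eps\chi_p .\]
Let $\varphi\geq0$ be a smooth function with compact support, and consider the curves
\[c_\theta=\big(x,\,s+\theta\varphi V(s)\big).\]
They lie in $T_+$ for small $\theta\geq0$. If $\varphi$ is supported in $\{s_p>0\}$, they also do for small $\theta\leq0$. At $\theta=0$, the derivative with respect to $\theta$ of the speed of $c_\theta$ in $T$ is
\[\dot\varphi\,\dot s_p+\varphi s_p\,g_B(\dot s,\dot s)+\varphi s_p\,\kappa^2w^2|\dot x|^2=\dot\varphi\,\dot s_p+\varphi s_p .\]
As $c$ is minimizing, we obtain
\[\int e^F\Big(\dot\varphi\,\dot s_p+\varphi\big((1+F)s_p-\eps\chi_p\big)\Big)\geq0,\]
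with equality if $\varphi$ is supported in $\{s_p>0\}$. In the natural parameter, this says that the left side of \eqref{motion} is at most the right side as a distribution, and that both sides agree on $\{s_p>0\}$.

Suppose that $s_p$ vanishes at some time $t_0$. We have $s_p\geq0$ and $s_p''\leq s_p$. So $s_p$ is semiconcave and has a minimum at $t_0$, which forces both one-sided derivatives to vanish there. By Gr\"onwall's lemma $s_p$ is identically zero. The inequality then gives $\chi_p=0$ along $c$, and \eqref{motion} holds in this case too. Finally $s_p$ is $C^2$ because the right side of \eqref{motion} is continuous.
\end{proof}

The space $T_+$ is not locally compact, so we cut it down. Let $\rho_p$ be the distance in $T$ to the point $(p,0)$ and define
\[W=\Big\{(x,s)\in T_+\ \Big|\ \sum_{p\in P}s_p^2\,e^{\rho_p/2}\leq\frac{\kappa^2}4\Big\}.\]
This is a closed $\Gamma$-invariant set containing $X\times\{0\}$.

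\begin{lemma}\label{proper}
The set $W$ is convex in $e^FT_+$ and the projection $W\to X$ is a proper map.
\end{lemma}

\begin{proof}
Let $c$ be a naturally parametrized geodesic with endpoints in $W$. These endpoints belong to $\{|s|\leq\kappa/2\}$, which is the neighborhood of radius $\arsinh(\kappa/2)\geq10\eta$ of $X\times\{0\}$. By Corollary~\ref{tubes} the whole of $c$ lies in this set, so Lemma~\ref{ode} applies.

Fix $p$, and let $E=e^{\rho_p/2}$ and $q_p=s_p^2E$. Along $c$ we have $|\rho_p'|\leq e^F$, and Lemma~\ref{transfer} gives $\rho_p''\geq-5\eta e^{2F}$. Using $2s_p'^2+2s_ps_p'\rho_p'\geq-s_p^2\rho_p'^2/2$ and then \eqref{motion}, we compute
\begin{align*}
q_p''&=E\Big(2s_p'^2+2s_ps_p''+2s_ps_p'\rho_p'+\tfrac14s_p^2\rho_p'^2+\tfrac12s_p^2\rho_p''\Big)\\
&\geq e^{2F}E\Big(\big(2(1-\eta)-\tfrac14-\tfrac52\eta\big)s_p^2-2\eps\chi_ps_p\Big)\\
&\geq e^{2F}\big(q_p-2\eps^2\chi_p^2E\big).
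\end{align*}
For the last line, note that the coefficient of $s_p^2$ exceeds $3/2$ and that $2\eps\chi_ps_p\leq s_p^2/2+2\eps^2\chi_p^2$.

Where $\chi_p\neq0$ we have $\rho_p\leq5\kappa$, hence $E\leq2$. So any sum $Q$ of finitely many of the $q_p$ satisfies
\[Q''\geq e^{2F}(Q-4m\eps^2)\geq e^{2F}(Q-\kappa^2/4).\]
By the maximum principle, $Q\leq\kappa^2/4$ along $c$. This proves that $W$ is convex.

Now let $A\subset X$ be compact. If $(x,s)\in W$ and $x\in A$, then $\rho_p\geq\kappa d(p,A)$, so
\[\sum_{d(p,A)>n}s_p^2\leq e^{-\kappa n/2}\qquad\text{for all }n.\]
Only finitely many $p$ satisfy $d(p,A)\leq n$. Hence the preimage of $A$ in $W$ is totally bounded. Being complete, it is compact.
\end{proof}

\subsection{Separation of lines}

\begin{proof}[Proof of Proposition~\ref{separation}]
Let $d_W$ be half the distance of $e^FT_+$, restricted to $W$. By Lemma~\ref{proper}, $(W,d_W)$ is a proper CAT($-1$) space on which $\Gamma$ acts geometrically. We have $d_W\geq d_T/3$, so the projection to $X$ has Lipschitz constant at most $3/\kappa=30D$.

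Let $\ell$ be a line of $X$, and let $U_\ell$ be the set of points of $W$ whose distance in $T$ to $\ell\times\{0\}$ is at most $\kappa/10$. By Corollary~\ref{tubes} this set is convex in $W$. The geodesics of $W$ from $(\ell(-n),0)$ to $(\ell(n),0)$ lie in $U_\ell$, so they meet a fixed compact set and subconverge to a line contained in $U_\ell$. Two lines contained in $U_\ell$ are at finite Hausdorff distance, hence equal. We call this line $\ell^\sharp$. Its uniqueness shows that $\ell\mapsto\ell^\sharp$ is equivariant.

Let $c=(x,s)\colon\R\to W$ be a natural parametrization of $\ell^\sharp$. Then $d(x(t),\ell)\leq1/10$ for all $t$. Each $s_p$ is a bounded non-negative solution of \eqref{motion}, and $1/2\leq e^{2F}(1+F)\leq1$. We draw two consequences.
\begin{enumerate}[label=(\alph*)]
\item If $\chi_p$ vanishes along $c$, then so does $s_p$. Indeed $s_p$ is then convex and bounded, hence constant, and the constant is zero by \eqref{motion}.
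\item In all cases $s_p-s_p''\geq\eps\chi_p/2$. Since $s_p$ and its first two derivatives are bounded, we may integrate by parts against $e^{-|t|}/2$ to get
\[s_p(0)\geq\frac\eps4\int_\R e^{-|t|}\chi_p(x(t))\,dt .\]
\end{enumerate}

Now assume that the overlap of $\ell_1$ with $\ell_2$ is at most $D$. Let $z_1\in\ell_1^\sharp$ and $z_2\in\ell_2^\sharp$. If their projections to $X$ are at distance at least $1$, then $d_T(z_1,z_2)\geq\kappa\geq\kappa^{3/2}$.

Suppose instead that these projections are at distance less than $1$. Let $c=(x,s)$ be a natural parametrization of $\ell_1^\sharp$ with $c(0)=z_1$, and let $y(t)$ be the projection of $x(t)$ to $\ell_1$. Then $d(y(0),\ell_2)\leq2$. The curve $c$ is a geodesic of $e^FT_+$, where it has speed $e^{2F}$. As $F\leq0$, it follows that $d_T(c(t),c(0))\geq e^{-2\eta}|t|$. Thus for $t\geq1$
\[d(y(t),y(0))\geq\frac{e^{-2\eta}-\kappa/5}\kappa>D .\]
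By the assumption on the overlap, $d(y(t),\ell_2)>10$ for all $t\geq1$.

Let $S$ be the set of $p\in P$ such that $\chi_p(x(t))\neq0$ for some $t\in[1,2]$. The points of $S$ are at distance more than $5$ from $\ell_2$. By (a), the coordinates of $z_2$ indexed by $S$ are zero. By (b), those of $z_1$ satisfy
\[\sum_{p\in S}s_p(0)\geq\frac\eps4\int_1^2e^{-t}\,dt\geq\frac\eps{20}.\]
The path $x([1,2])$ has length at most $1/\kappa$, so $S$ has at most $2m/\kappa$ elements. Since $s$ is $2$-Lipschitz, the Cauchy--Schwarz inequality yields
\[d_T(z_1,z_2)\geq\frac12\cdot\frac\eps{20}\sqrt{\frac\kappa{2m}}=\frac{\eps_0}{40\sqrt{2m}}\,\kappa^{3/2}.\]
In both cases we obtain the required bound, with $c_0$ depending only on $m$.
\end{proof}

\section{Small cancellation quotients}

From the coarse theory we only use the fact that a small cancellation family generates no short element.

\begin{theorem}[{\cite[\S 5]{DG}, see also \cite[\S 6]{Cou} and \cite[\S 5]{DGO}}]\label{short}
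There is a constant $\lambda_0>0$ with the following property. Let $\Gamma$ act geometrically on a proper CAT($-1$) space $X$. Let $R$ be a conjugation invariant set of hyperbolic isometries of translation length at least $L$, satisfying condition (i) of Theorem~\ref{main} with $1\leq D\leq\lambda_0L$. Then every non-trivial element of $\langle R\rangle$ moves every point of $X$ by at least $\lambda_0L$.
\end{theorem}

In these references the metric is rescaled so that $L$ becomes a fixed large number, the hyperbolicity constant and the overlaps being then small. The conclusion is a universal lower bound on displacements in the cone-off, hence also in the rescaled space. Note that (i) makes $\langle r\rangle$ normal in the stabilizer of the axis of $r$.

Once the axes have been separated, the plan is as follows. We attach a thin hyperbolic strip along each of them. We then apply a conformal factor which decreases towards the axis and keeps decreasing across the strip. After this change the strip narrows towards its free side, so that in the quotient it can be closed up by a cone. The last step is the warped product filling used in \cite{FM}. This gives the next statement, in which the required length is inversely proportional to the separation.

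\begin{theorem}\label{coning}
Let $\Gamma$ act geometrically on a proper CAT($-1$) space $W$. Let $0<r\leq1$ and let $\mathcal L$ be an invariant set of lines of $W$, pairwise at distance at least $5r$. Let $K$ be a normal subgroup of $\Gamma$ such that
\begin{itemize}
\item the groups $K_\ell=K\cap\Stab(\ell)$, for $\ell\in\mathcal L$, are non-trivial and generate $K$,
\item every non-trivial element of $K$ moves every point of $W$ by at least $400/r$.
\end{itemize}
Then $\Gamma/K$ is a CAT($-1$) group.
\end{theorem}

\begin{proof}
Let $\alpha=r/20$ and define $\delta>0$ by $\tanh\delta=\alpha/2$.

\medskip
\textbf{Step 1: strips.} For $\ell\in\mathcal L$ let $S_\ell=\ell\times[0,\delta]$, with the metric $\cosh^2(y)\,dt^2+dy^2$. This is a convex subset of the hyperbolic plane, and its side $\{y=0\}$ is a geodesic. We glue this side to $\ell$, for every $\ell\in\mathcal L$. The resulting space $W_1$ is proper and contractible. It is CAT($-1$) by Reshetnyak's gluing theorem and the Cartan--Hadamard theorem \cite[II.11.1 and II.4.1]{BH}. The action of $\Gamma$ extends to a geometric action on $W_1$.

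Let $W_\ell$ be the closed convex set $(W_1\setminus S_\ell)\cup\ell$. We define a $1$-Lipschitz function $b_\ell$ on $W_1$ by
\[b_\ell=d_\ell\ \text{ on }W_\ell,\qquad b_\ell=-y\ \text{ on }S_\ell .\]
We claim that $b_\ell''\geq-1$. On $W_\ell$ this function is convex, and on $S_\ell$ we have $y''=(1-y'^2)\tanh y\leq1$. It remains to consider a geodesic $c$ which passes at time $0$ from $W_\ell$ into $S_\ell\setminus\ell$, and to check that the derivative of $b_\ell\circ c$ does not jump down.

The outgoing direction makes angles $\theta$ and $\pi-\theta$ with the two directions of $\ell$, for some $\theta\in(0,\pi/2]$. The right derivative of $b_\ell\circ c$ is then $-\sin\theta$. By the triangle inequality for angles, the backward direction of $c$ makes an angle at least $\theta$ with both directions of $\ell$. Angle comparison gives $d(c(-t),\ell)\geq t\sin\theta$. So the left derivative is at most $-\sin\theta$, and the claim is proved.

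\medskip
\textbf{Step 2: conformal change.} Consider the non-decreasing $C^1$ function
\[\phi(t)=\begin{cases}t-r&\text{if }t\leq0,\\ -(2r-t)^2/(4r)&\text{if }0\leq t\leq2r,\\ 0&\text{if }t\geq2r.\end{cases}\]
It satisfies $\phi'\leq1$ and $\phi''\geq-1/(2r)$. Let $G=\alpha\sum_{\ell\in\mathcal L}\phi\circ b_\ell$. The supports of the summands are pairwise at distance at least $r$. Thus $G$ is an invariant, bounded, non-positive Lipschitz function, and
\[G''\geq-\alpha\left(1+\frac1{2r}\right)\geq-\frac18 .\]
By Theorem~\ref{LS}, the space $W_2=e^GW_1$ is CAT($-1/2$).

On $S_\ell$ we have $G=-\alpha(y+r)$. Use the coordinate $\tau\in[0,\tau_0]$ defined by $d\tau=e^Gdy$. The new length element on $S_\ell$ is $f(\tau)^2dt^2+d\tau^2$, where $f=e^G\cosh y$. Differentiating with respect to $\tau$, we find
\[f'=\sinh y-\alpha\cosh y,\qquad f''=e^{-G}(\cosh y-\alpha\sinh y)\geq f/2 .\]
In particular $f'(\tau_0)=-\frac\alpha2\cosh\delta$, whereas $f(\tau_0)\leq\cosh\delta$.

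Let $k=\alpha/4$. We extend $f$ beyond $\tau_0$ as a $C^1$ function, by solving $f''=k^2f$. Since $f'(\tau_0)<-kf(\tau_0)$, the solution vanishes at some $\tau_1>\tau_0$. On $[\tau_0,\tau_1]$ we have
\[f(\tau)=\frac Ak\sinh\big(k(\tau_1-\tau)\big),\qquad\text{with }A=\sqrt{f'(\tau_0)^2-k^2f(\tau_0)^2}\geq\frac\alpha3=\frac r{60}.\]
The inequality $f''\geq k^2f$ holds on the whole of $(0,\tau_1)$.

\medskip
\textbf{Step 3: discs.} The group $K$ acts freely and properly on $W_2$. Each $K_\ell$ acts freely on $\ell$, so it is generated by a translation of length at least $400/r$. The space $W_2/K$ contains one annulus $S_\ell/K_\ell$ for each $K$-orbit in $\mathcal L$. We extend this annulus to the disc obtained from $(\ell/K_\ell)\times[0,\tau_1]$ by collapsing $\{\tau=\tau_1\}$ to a point, with the length element $f(\tau)^2dt^2+d\tau^2$. Let $\overline X$ be the resulting length space.

We check that $\overline X$ is locally CAT($-k^2$). Near a point of $W/K$ it is isometric to an open subset of $W_2$. Near a point of a disc with $0<\tau<\tau_1$, it is a warped product of two intervals with $f''\geq k^2f$, which has curvature at most $-k^2$ \cite{AB}. Near the center of a disc it is a cone of constant curvature $-k^2$, with total angle at least
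\[A\cdot\frac{400}r\geq\frac{400}{60}>2\pi .\]
Such a cone is CAT($-k^2$) \cite[II.3.14]{BH}.

The fundamental group of $W_2/K$ is $K$. The discs kill the subgroups $K_\ell$, which generate $K$. Hence $\overline X$ is simply connected.

The group $\Gamma/K$ acts on $\overline X$ by isometries. Its action on $W_2/K$ is proper and cocompact. The discs are compact and form a locally finite family with finitely many orbits, because $\mathcal L$ is uniformly separated. So $\overline X$ is locally compact, and the action on $\overline X$ is proper and cocompact. In particular $\overline X$ is complete and proper. By the Cartan--Hadamard theorem it is CAT($-k^2$), and it becomes CAT($-1$) once its metric is multiplied by $k$.
\end{proof}

\begin{remark}\label{stabilizers}
If $\Gamma$ is torsion-free, the point stabilizers of $\Gamma/K$ in $\overline X$ are cyclic. Indeed the action on $W_2/K$ is free, and the stabilizer of a disc is a quotient of the cyclic group $\Stab(\ell)$.
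\end{remark}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $c_0$ and $\lambda_0$ be given by Proposition~\ref{separation} and Theorem~\ref{short}, and let $C=60000/(c_0\lambda_0)$. Given $D$ and $R$, let $W$ be the space of Proposition~\ref{separation}. Let $\mathcal L$ be the set of lines $\ell^\sharp$, where $\ell$ is the axis in $X$ of an element of $R$. By (i), two distinct axes have overlap at most $D$. So the lines of $\mathcal L$ are pairwise at distance at least $5r$, where $r=c_0D^{-3/2}/5$.

Let $K=\langle R\rangle$. An element of $R$ with axis $\ell$ preserves $\ell^\sharp$, so the first hypothesis of Theorem~\ref{coning} holds. By Theorem~\ref{short}, non-trivial elements of $K$ move the points of $X$ by at least $\lambda_0CD^{5/2}$. Therefore they move the points of $W$ by at least
\[\frac{\lambda_0CD^{5/2}}{30D}=\frac{2000\,D^{3/2}}{c_0}=\frac{400}r .\]
Theorem~\ref{coning} now applies.
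\end{proof}

\appendix

\section{Overlaps of random relators}\label{random}

Theorem~\ref{generic} follows from Theorem~\ref{main} by a counting argument of a standard kind, compare \cite{Oll,FW}. We include it because we need a sublinear bound on the pieces.

We keep the notation of Theorem~\ref{generic} and write $|g|=d(o,go)$. The implicit constants in $O(\cdot)$ depend only on the action and on $o$. We use three facts.

First, by a theorem of M.~Coornaert \cite{Coo}, there is $h>0$ such that the number of $g\in\Gamma$ with $|g|\leq t$ lies between two positive multiples of $e^{ht}$, for all $t\geq0$. So for fixed $n$ and for $t\leq L$, there are $O(L^{n-1}e^{ht})$ sequences of $n$ elements with total length at most $t$.

Second, the orbit of $o$ is coarsely dense. Cutting the segment $[o,go]$ into pieces therefore gives a factorization of $g$, in which the length of each factor is that of the corresponding piece up to $O(1)$.

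Third, the non-trivial elements of $\Gamma$ are hyperbolic, and their translation lengths $\|g\|$ are bounded away from zero. Comparison with the hyperbolic plane then gives
\begin{equation}\label{displacement}
d(x,gx)=\|g\|+2d(x,\ell_g)+O(1),
\end{equation}
where $\ell_g$ is the axis of $g$.

\begin{proof}[Proof of Theorem~\ref{generic}]
Let $D=L^{3/8}$ and $\gamma_i=[o,g_io]$. We say that an event concerning one or two of the $g_i$ is \emph{rare} if its probability is $O(L^2e^{-hD})$. Since $N^2L^2e^{-hD}\to0$, we may discard boundedly many rare events for each pair of indices.

\medskip
\emph{Translation lengths.} It is rare that $|g_i|\leq L-D$. If the Gromov product of $g_io$ and $g_i^{-1}o$ at $o$ is at least $D$, and $|g_i|>L-D$, then $g_i=ubu^{-1}$ with $|u|\leq D+O(1)$ and $|b|\leq L-2D+O(1)$. This is rare as well.

Outside these events we have $|g_i^2|\geq2|g_i|-2D$. Applying \eqref{displacement} to $g_i$ and $g_i^2$, we get $\|g_i\|\geq L-3D-O(1)$, which exceeds $L/2$ for large $L$. Let $z_i$ be the projection of $o$ to the axis of $g_i$. By \eqref{displacement} and hyperbolicity, the fundamental segment $[z_i,g_iz_i]$ lies within distance $O(1)$ of $\gamma_i$.

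\medskip
\emph{Long overlaps give matches.} Suppose that a conjugate of $g_i$ and a conjugate of $g_j$ generate different subgroups, and that their axes have overlap more than $50D$. Fundamental segments are much longer than $50D$. So some part of the overlap, of length $16D$, stays within distance $O(1)$ of a single fundamental segment on each axis. We obtain an element $f\in\Gamma$ and two segments $I\subset\gamma_i$ and $J\subset\gamma_j$, of length $10D$, such that $fI$ and $J$ are at Hausdorff distance $O(1)$. If $i=j$ then $f\neq1$, because the two conjugates are different. We show that the existence of such a match is rare.

\emph{Case 1: $i\neq j$.} We have $g_j=aub$ with $|a|+|b|\leq L-10D+O(1)$, where $u$ belongs to a set of $O(L)$ elements determined by $g_i$. By independence, this is rare.

\emph{Case 2: $i=j$, and some subsegment of $I$ of length $D$ is disjoint from the corresponding subsegment of $J$.} Then $g_i=aubvc$ with $|u|\leq D+O(1)$ and $|a|+|b|+|c|\leq L-2D+O(1)$, and there are $O(1)$ choices for $v$ once $u$ is known. This leaves $O(L^2e^{h(L-D)})$ possibilities for $g_i$, so this case is rare.

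\emph{Case 3: $i=j$, and Case 2 does not occur.} The match must then preserve the orientation of $\gamma_i$ and shift $I$ by at most $D$. So $f$ moves every point of $I$ by at most $D+O(1)$. By \eqref{displacement}, the segment $I$ is within distance $D/2+O(1)$ of $\ell_f$. Its middle part of length $8D$ is therefore within distance $O(1)$ of $\ell_f$.

Write $g_i=aub$, where $u$ corresponds to this middle part, and let $f_0=a^{-1}fa$. We have $|f_0|\leq D+O(1)$, and the points $o$ and $uo$ are within distance $O(1)$ of the axis of $f_0$. Since $|u|=8D+O(1)$, there are $O(1)$ choices for $u$ once $f_0$ is known. This leaves $O(Le^{h(L-7D)})$ possibilities for $g_i$, so this case is rare too.

\medskip
\emph{Conclusion.} With probability tending to $1$, the conjugates of the $g_i$ satisfy condition (i) of Theorem~\ref{main} with $50D$ in place of $D$, and their translation lengths are at least $L/2$. Since $D^{5/2}=L^{15/16}$, condition (ii) holds for large $L$. So the quotient is a CAT($-1$) group.

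It remains to see that it is infinite. The group $\Gamma$ is not abelian, and by Theorem~\ref{short} a fixed non-trivial commutator survives in the quotient when $L$ is large. If the quotient were finite, it would fix a point of $\overline X$. By Remark~\ref{stabilizers} it would then be cyclic, which is a contradiction.
\end{proof}

\end{document}
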